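\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{indentfirst}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}

\newcommand{\fk}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\hg}{\wh{\fk{g}}}
\newcommand{\hG}{\wh{G}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}^1}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Hck}{\mathcal{H}\mathrm{ck}}
\newcommand{\Sph}{\mathrm{Sph}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\Pure}{\mathrm{Pure}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
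\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Gys}{Gys}
\DeclareMathOperator{\cl}{cl}

\title{\Large Derived geometric Satake equivalence and wavefront sets\\ on the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The derived Satake category acts on sheaves on the stack $\Bun_G$ of Fargues--Scholze, and this action is expected to detect Arthur's $\mathrm{SL}_2$.
We prove that it controls wavefront sets as Jiang's conjecture predicts: the basic stalks of a sheaf of Arthur type at least $\wh{\OO}$ have no generalized Whittaker model beyond the Barbasch--Vogan dual of $\wh{\OO}$.
We then prove the conjectural upper bound on wavefront sets for Langlands quotients with trivial monodromy, in a form that uses only the Fargues--Scholze parameter.
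Both results hold for every connected reductive group over every $p$-adic field, in arbitrary depth.
\end{abstract}

\section{Introduction}
Let $F$ be a finite extension of $\mathbb{Q}_p$ and $G$ a connected reductive group over $F$.
Fargues--Scholze \cite{FS} attach a semisimple $L$-parameter $\varphi_\pi$ to each irreducible smooth representation $\pi$ of $G(F)$, by letting perverse sheaves on the local Hecke stack act on $\mc{D}(\Bun_G)$.
The whole derived category $\Sph$ of such kernels acts as well, and the derived geometric Satake equivalence computes it:
\begin{equation}\label{eqn:derSat}
\Sph\simeq \Sym(\hg[-2])\text{-}\mathrm{mod}^{\mathrm{perf}}(\mc{D}\Rep(\hG)).
\end{equation}
This is due to Bezrukavnikov--Finkelberg \cite{BF} in equal characteristic and to Bando \cite{Ban1} in mixed characteristic.
In \cite{Ban2}, Bando gives the Weil-equivariant version over $\Div$, with a view to enhancing the spectral action.
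Following \cite{AG}, one expects the additional operators to detect Arthur's $\mathrm{SL}_2$.

By (\ref{eqn:derSat}), every $K\in\Sph$ has a support, which is a closed cone in $\hg^*$.
Let $\wh{\OO}$ be a nilpotent orbit of $\hG$.
We say that $A\in\mc{D}(\Bun_G)$ has \emph{Arthur type at least $\wh{\OO}$} if $K\star A=0$ whenever the support of $K$ does not contain $\wh{\OO}$.
For example, this holds if each $K$ acts on $A$ through its fiber at a point of $\wh{\OO}$, as is expected of the eigensheaf of an Arthur parameter.

In harmonic analysis, Arthur's $\mathrm{SL}_2$ is conjectured to govern the geometric wavefront set $\WF(\pi)$.
Let $d$ be the Barbasch--Vogan duality.
The local form of Jiang's conjecture \cite{Jia,LiS} predicts that $\WF(\pi)\subset\ol{d(\wh{\OO})}$ for the members of an Arthur packet whose $\mathrm{SL}_2$ has orbit $\wh{\OO}$.
Our first result is its geometric form.

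\begin{thm}\label{thm:main}
Let $A\in\mc{D}(\Bun_G)$ have Arthur type at least $\wh{\OO}$, and let $b\in B(G)$ be basic.
Then every irreducible subquotient $\pi$ of the $G_b(F)$-representation $H^*(i_b^*A)$ satisfies
\[
\WF(\pi)\subset\ol{d(\wh{\OO})}.
\]
\end{thm}

Our second result does not mention sheaves.
For a semisimple parameter $\varphi$, put
\[
\mc{V}_\varphi:=H^0(W_F,\hg^*_\varphi(1))\subset\hg^*.
\]
This is a vector space of nilpotent elements.
We call $\varphi$ \emph{supercuspidal} if it factors through no proper parabolic subgroup of the $L$-group.

\begin{thm}\label{thm:mainrep}
Let $Q\subset G$ be a parabolic subgroup with Levi subgroup $L$, and let $\sigma$ be an irreducible supercuspidal representation of $L(F)$.
Assume that $\varphi_\sigma$ is supercuspidal and that the central exponent of $\sigma$ is weakly dominant for $Q$.
Then every irreducible quotient $\pi$ of the normalized induction $\Ind_{Q(F)}^{G(F)}\sigma$ satisfies
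\[
\WF(\pi)\subset\ol{d(\hG\cdot\xi)}\qquad\text{for all }\xi\in\mc{V}_{\varphi_\pi}.
\]
\end{thm}

We call these $\pi$ the Langlands quotients with trivial monodromy.
Under the usual desiderata for the local Langlands correspondence, they are exactly the representations whose parameter is trivial on the Deligne $\mathrm{SL}_2$.
The assumption on $\varphi_\sigma$ is automatic if $L$ is a torus or has split adjoint group of type $A$, by \cite[Theorems IX.6.1, IX.7.4]{FS}.

The upper bound conjecture of Ciubotaru--Kim \cite{CK} and Hazeltine--Liu--Lo--Shahidi \cite{HLLS} asserts that $\WF(\pi)\subset\ol{d(\hG\cdot N)}$, where $N$ is the monodromy operator of the Aubert dual of $\pi$.
For any correspondence refining that of \cite{FS}, the orbit of $N$ meets $\mc{V}_{\varphi_\pi}$.
So Theorem \ref{thm:mainrep} proves this conjecture for the above $\pi$.
If $\varphi_\pi$ comes from an Arthur parameter that is trivial on the Deligne $\mathrm{SL}_2$, the theorem also gives Jiang's bound for $\pi$.
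The bound is attained by the spherical representations with real Satake parameter studied in \cite{CMO}.

Earlier cases of these conjectures concern general linear groups \cite{MW}, various representations of depth zero \cite{Wal,CMO,CK,GW}, and classical groups.
For split classical groups, Atobe--Ciubotaru \cite{AC} prove both conjectures for large $p$ under a further hypothesis; see also \cite{LiS}.
These works use explicit classifications, parahoric restriction or endoscopic character identities.
To our knowledge, Theorem \ref{thm:mainrep} is the first such result that covers exceptional groups in positive depth and all residue characteristics.
We do not prove the upper bound conjecture for representations with nontrivial monodromy, and we prove no lower bound.

The proof of Theorem \ref{thm:main} starts by writing the generalized Whittaker functor of a nilpotent orbit $\OO$ as the pairing with a single sheaf on the $B_{\mathrm{dR}}^+$-affine Grassmannian.
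We then show that a power of the ideal of $\ol{d(\OO)}$ kills this sheaf.
For this we use the equivalence of Arkhipov--Bezrukavnikov--Ginzburg \cite{ABG} to turn pure sheaves into a tilting generator on the Springer resolution, as in \cite{BeM}.
A simple module over its endomorphism algebra has nonzero Euler characteristic, and this reduces the claim to a known property of Springer representations.
The use of that property, and of Whittaker models for parahoric quotients, is modeled on Barbasch--Moy \cite{BaM} and on \cite{CMO}.
On algebraic curves, F\ae rgeman--Raskin \cite{FR} treat the regular orbit, and Lysenko \cite{Lys} formulates conjectures for general orbits.

For Theorem \ref{thm:mainrep}, we show that the derived Satake operators at a fixed point do not commute with Hecke operators at a moving point.
The commutator is a derivative.
This is the first-order part of the factorization structure studied on algebraic curves in \cite{Ber,CR,BSV}, and we prove it directly.
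It forces the annihilator of any Hecke eigensheaf with semisimple eigenvalue $\varphi$ to vanish on $\mc{V}_\varphi$.
We then build such an eigensheaf from the projective cover of $\pi$.

\subsubsection*{Plan of paper}
Notation and the results we quote are collected in \S\ref{sec:prelim}.
The local computation on the affine Grassmannian occupies \S\ref{sec:local}, and Theorem \ref{thm:main} is deduced from it in \S\ref{sec:global}.
In \S\ref{sec:moving}, we compute the commutator and apply it to eigensheaves.
Theorem \ref{thm:mainrep} is proved in \S\ref{sec:reps}.

\section{Notation and Preliminaries}\label{sec:prelim}
\subsection{Fundamental notation}
Let $q$ be the cardinality of the residue field of $F$, and $C$ a completed algebraic closure of $F$.
Put $\Lambda=\ol{\mathbb{Q}}_\ell$ with $\ell\neq p$, and fix an isomorphism $\Lambda\cong\mathbb{C}$.
We write $W$ for the Weyl group, $\hG$ for the dual group over $\Lambda$, and ${}^LG$ for a finite Galois form of the $L$-group.
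A parameter $\varphi$ and a representation $V$ of ${}^LG$ give a $W_F$-representation $V_\varphi$.
Nilpotent orbits in a Lie algebra and in its dual are identified by an invariant form.

In \S\S\ref{sec:prelim}--\ref{sec:global}, we fix a nilpotent element $f\in\fk{g}(F)$ with geometric orbit $\OO$, and an $\fk{sl}_2$-triple containing it.
The associated cocharacter $\lambda$ gives a grading $\fk{g}=\bigoplus_i\fk{g}_i$ with $f\in\fk{g}_{-2}$.
Let $U\subset G$ be the unipotent subgroup with Lie algebra $\fk{g}_{\geq2}$.
Using the Killing form, define
\[
\chi\colon U\to\mathbb{G}_a,\qquad u\mapsto\langle f,\log u\rangle.
\]
Fix a nontrivial smooth character $\psi$ of $F$.
For a smooth representation $\Pi$ of $G(F)$, let $\Wh_f(\Pi)$ be its space of $(U(F),\psi\circ\chi)$-coinvariants.
This is an exact functor.

For irreducible $\pi$, the set $\WF(\pi)$ is the union of the closures of the geometric orbits of those $f$ with $\Wh_f(\pi)\neq0$.
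By \cite{MW,Var}, this agrees with the definition by the local character expansion.

We put $Z:=\ol{d(\OO)}\subset\hg^*$, and write $\fk{i}_Z\subset\Sym(\hg)$ for its ideal.

\subsection{Nilpotent orbits and Weyl groups}\label{ssc:cells}
The duality $d$ reverses the closure order, takes saturation from a Levi subgroup to induction, and satisfies
\begin{equation}\label{eqn:galois}
\OO\subset\ol{d(\wh{\OO})}\iff\wh{\OO}\subset\ol{d(\OO)};
\end{equation}
see \cite[Appendix]{BV}.
We normalize the Springer correspondence so that the trivial representation corresponds to the regular orbit.
The orbit attached to an irreducible representation is called its Springer support.
For nilpotent $\xi\in\hg^*$, we write $\mc{B}_\xi$ for the Springer fiber.

Let $G^{\mathrm{sc}}$ be the simply connected cover of the derived group, and let $H\subset G^{\mathrm{sc}}_C$ be the centralizer of $\lambda(-1)$.
Its Lie algebra $\fk{h}$ is the even part of the grading, and contains $f$.
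Choose a maximal torus $T$ containing the image of $\lambda$, and a Borel subgroup $B_H\supset T$ of $H$ with Lie algebra in $\fk{h}_{\leq0}$.
Put $\Fl=H/B_H$.

For $w$ in the Weyl group $W_H$, let $IC_w$ be the intersection complex of the Schubert variety in $\Fl$.
Put $C_w=\sum_yP_{y,w}(1)\,y\in\Lambda[W_H]$, where the $P_{y,w}$ are the Kazhdan--Lusztig polynomials.
The two-sided cell of $w$ determines a family of representations of $W_H$, and thus a special orbit $\wh{\OO}_w$ of $\wh{H}$.
The moment map sends the singular support of $IC_w$ into $\ol{d(\wh{\OO}_w)}\subset\fk{h}^*$; see \cite{BB,BV}.

We call $w$ \emph{degenerate} if $f\notin\ol{d(\wh{\OO}_w)}$.
The cell order is compatible with the closure order, so the degenerate $C_w$ span a two-sided ideal.
The irreducible representations killed by this ideal are those in the families of the nondegenerate cells.

\begin{lemm}\label{lemm:springer}
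If $H^*(\mc{B}_\xi)$ contains an irreducible representation of $W_H$ killed by all degenerate $C_w$, then $\xi\in Z$.
\end{lemm}
\begin{proof}
Let $E$ be such a representation, and let $E_0$ be the Springer representation of the special orbit $d(H\cdot f)$ of $\wh{H}$.
By (\ref{eqn:galois}), the special orbit of the family of $E$ lies in the closure of $d(H\cdot f)$.
In this situation, Achar--Aubert \cite[Proposition 3.3, Th\'eor\`eme 3.4]{AA} show that every constituent of $\Ind_{W_H}^WE$ has Springer support in the closure of that of the truncated induction $j_{W_H}^WE_0$.
Here Springer supports are taken for $\hG$.
Moreover, $\xi$ lies in the closure of the Springer support of every constituent of $H^*(\mc{B}_\xi)$.
So it suffices to show that $j_{W_H}^WE_0$ has Springer support $d(\OO)$.

Let $M$ be a minimal Levi subgroup of $G^{\mathrm{sc}}_C$ containing the $\fk{sl}_2$-triple.
Then $f$ is distinguished in $M$, hence even, and so $M$ is also a Levi subgroup of $H$.
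Thus $d(H\cdot f)$ and $d(\OO)$ are both induced from $d(M\cdot f)$.
Induction of orbits corresponds to truncated induction \cite{LS}, and the claim follows by transitivity.
\end{proof}

\subsection{Sheaves on v-stacks}\label{ssc:sheaves}
All v-stacks, including $\Bun_G$ and $\Div$, are base changed to $\Spd C$.
We write $x$ for the tautological point of $\Div$, and for the corresponding point of the Fargues--Fontaine curve.
We need six functors with excision and with coefficients in $\Lambda$, so we use
\[
\mc{D}(X):=\mc{D}_{\mathrm{mot}}(X)\otimes_{\mc{D}_{\mathrm{mot}}(C)}\mc{D}(\Lambda).
\]
This is the base change of Scholze's motivic sheaves \cite{Sch1,Sch2} along the $\ell$-adic realization.
By \cite{Sch2}, the constructions of \cite{FS} are available in this theory.
We use the following facts.

\begin{enumerate}
\item[(D1)] The category $\mc{D}(\Bun_G)$ is the category $\mc{D}_{\mathrm{lis}}(\Bun_G,\Lambda)$ of \cite{FS}.
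On the stratum $i_b\colon\Bun_G^b\to\Bun_G$, we get complexes of smooth $G_b(F)$-representations.
The compactly supported cohomology of $\mathbb{A}^1$, and of a positive Banach--Colmez space, is one-dimensional.

\item[(D2)] Complexes of Weil--Deligne representations form a full subcategory of $\mc{D}(\Div)$, on which global sections compute $H^*(W_F,-)$.
For $V\in\Rep({}^LG)$, the Hecke operator
\[
T_V\colon\mc{D}(\Bun_G)\to\mc{D}(\Bun_G\times\Div)
\]
takes values in the full subcategory of Weil--Deligne objects.
These are objects of $\mc{D}(\Bun_G)$ with a smooth $W_F$-action and an equivariant monodromy map $N$ to their $(-1)$-twist.
Hecke operators preserve compact objects and ULA objects.
They extend to the spectral action of perfect complexes on the stack $\Par$ of Weil--Deligne parameters.

\item[(D3)] Let $X$ be a variety over $C$.
The analogous base change of the category of \'etale motives on $X$ embeds fully faithfully in $\ell$-adic sheaves, because realization commutes with the six functors.
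Analytification maps it to $\mc{D}(X^\diamondsuit)$, compatibly with pullback, tensor product and $!$-pushforward.
So we may compute with algebraic sheaves of geometric origin in the usual way, and then analytify.
\end{enumerate}

\subsection{Preliminaries on derived Satake}\label{ssc:satake}
Let $\Gr=LG/L^+G$ and $\Hck=L^+G\backslash\Gr$ be the affine Grassmannian and the local Hecke stack at $x$.
Let $t$ be a uniformizer of $B^+_{\mathrm{dR}}$.
We write $\mc{S}_V$ for the Satake sheaf of $V\in\Rep(\hG)$, and $\Sph\subset\mc{D}(\Hck)$ for the thick subcategory that these sheaves generate.
It acts on $\mc{D}(\Gr)$ on the right and on $\mc{D}(\Bun_G)$ on the left.
The fiber of $T_VA$ at $x$ is $\mc{S}_V\star A$.
Reversing the orientation of the Hecke stack changes parameters by the Chevalley involution, which does not affect our statements.

Let $\Gr^\circ$ be the neutral component, and let $I\subset LG^{\mathrm{sc}}$ be an Iwahori subgroup containing $L^+T$.
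A \emph{Bott--Samelson sheaf} is the pushforward of the constant sheaf from one of the usual iterated $\mathbb{P}^1$-bundles over $\Spd C$ mapping $I$-equivariantly to $\Gr^\circ$.
Let $\Pure\subset\mc{D}(\Gr^\circ)$ consist of the summands of finite sums of shifts of these sheaves.
We call its objects \emph{pure}.

\begin{prop}\label{prop:compare}
\begin{enumerate}
\item Realization identifies $\Sph$ with the monoidal category $\mc{D}^{\mathrm{ULA}}(\Hck_{G,\Spd C},\ol{\mathbb{Q}}_\ell)$ of \cite{Ban2}.
\item The category $\Pure$, with its shifts, stalks and right action of Satake sheaves on $\Gr^\circ$, is equivalent to its analogue on the complex affine Grassmannian.
\item The extension by zero of the constant sheaf on an $I$-orbit in $\Gr^\circ$ lies in the thick subcategory generated by $\Pure$.
\end{enumerate}
\end{prop}
\begin{proof}
We use the pullback functors of \cite[Proposition 3.1]{Ban2}.
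They come from the family over $\Spd\mc{O}_C$ and from the family of \cite{Ban1}, which joins the Witt vector and equal characteristic Grassmannians and affine flag varieties.
We then pass to $\mathbb{C}$ through the family over $\mathbb{Z}$.

Bott--Samelson spaces exist in each of these families.
By the usual induction on the length of the word, the preimage of an Iwahori orbit is paved by iterated affine bundles over that orbit.
Hence the fiber product of two Bott--Samelson spaces is paved by iterated affine bundles over the base.
Its Borel--Moore homology computes the morphisms between the two sheaves.
The paving shows that this homology is a sum of Tate objects and commutes with base change.
So realization and all the pullback functors are fully faithful on these sheaves.

The same holds for $L^+G$-equivariant Bott--Samelson spaces, by descent.
All the functors commute with convolution, and each Satake sheaf is a summand of an equivariant Bott--Samelson sheaf.
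This gives (1) and (2).
Part (3) follows from the paving by excision and induction on the dimension of the orbit.
\end{proof}

In particular, we have the monoidal equivalence (\ref{eqn:derSat}), which extends the geometric Satake equivalence.
A $\hG$-stable subspace $J\subset\Sym^m(\hg)$ gives a morphism
\[
\gamma_J\colon\mc{S}_J\to\one[2m].
\]
By \cite[Theorem 1.1]{Ban2}, $\gamma_{\hg}$ extends over $\Div$ to a morphism $\mc{S}_{\hg}(-1)\to\one[2]$.

Let $A$ be an object of a left or right $\Sph$-module category.
We write $\gamma_{J,A}$ for the action of $\gamma_J$ on $A$.
A homogeneous $\hG$-stable ideal $\fk{a}\subset\Sym(\hg)$ is said to \emph{kill} $A$ if $\gamma_{J,A}=0$ for all homogeneous $\hG$-stable $J\subset\fk{a}$.
Since (\ref{eqn:derSat}) is monoidal, the commutativity constraint identifies
\begin{equation}\label{eqn:central}
\gamma_{J,\mc{S}_V\star A}=\mc{S}_V\star\gamma_{J,A}.
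\end{equation}
So an ideal that kills $A$ also kills every $\mc{S}_V\star A$.
By naturality, if $\fk{a}$ and $\fk{a}'$ kill two terms of an exact triangle, then $\fk{a}\fk{a}'$ kills the third.

\section{Whittaker averaging on the affine Grassmannian}\label{sec:local}
\subsection{The parahoric subgroup of a nilpotent element}
Let $P\subset LG^{\mathrm{sc}}$ be the parahoric subgroup of the point $\lambda/2$.
It is generated by $L^+T$ and the root subgroups $U_\alpha(t^nB^+_{\mathrm{dR}})$ with $n+\langle\alpha,\lambda\rangle/2\geq0$.
Its reductive quotient is $H$.
From now on $I\subset P$ is the preimage of $B_H$, so that $P/I=\Fl$.

Put $U':=P\cap LU$.
Its logarithm is $\bigoplus_{i\geq2}\fk{g}_i\otimes t^{-\lfloor i/2\rfloor}B^+_{\mathrm{dR}}$.
Its image in $H$ is the group $U_H$ with Lie algebra $\fk{h}_{\geq2}$.
The character $\chi$ induces a homomorphism
\[
U'\to t^{-1}B^+_{\mathrm{dR}}/B^+_{\mathrm{dR}}=\mathbb{A}^1.
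\]
It is trivial on $L^+U$, and it factors through the character $u\mapsto\langle f,\log u\rangle$ of $U_H$, which we also denote by $\chi$.

The fundamental exact sequence makes $H^0(\mc{O}(x))\to\mathbb{A}^1$ an $F$-torsor.
Let $\mc{L}$ be the local system on $\mathbb{A}^1$ attached to this torsor and to $\psi^{-1}$.
We use the same letter for its pullbacks.
The group $F$ acts trivially on the compactly supported cohomology of the connected group $H^0(\mc{O}(x))$, so
\begin{equation}\label{eqn:fourier}
R\Gamma_c(\mathbb{A}^1,\mc{L})=0.
\end{equation}

Let $j\colon\Omega:=U'/L^+U\to\Gr^\circ$ be the $U'$-orbit of the base point, and put
\[
\mc{W}_f:=j_!\mc{L}\in\mc{D}(\Gr).
\]
The aim of this section is the following theorem.

\begin{thm}\label{thm:local}
Some power of $\fk{i}_Z$ kills $\mc{W}_f$.
\end{thm}

On a bounded $P$-stable closed subset of $\Gr$, the group $U'$ acts through a finite-dimensional quotient, with action map $a$.
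We take this quotient large enough for $\mc{L}$ to descend, and put
\[
\Av(M):=a_!(\mc{L}\boxtimes M).
\]
Enlarging the quotient only shifts $\Av$, and we ignore this shift.
The functor $\Av$ commutes with the right action of $\Sph$.

\begin{lemm}\label{lemm:basic}
The sheaf $\mc{W}_f$ lies in the thick subcategory generated by $\Av(\Pure)$.
\end{lemm}
\begin{proof}
Let $U''$ be the kernel of $U'\to U_H$.
Since $B_H\cap U_H=1$, we have $I\cap LU=U''$.
The root subgroups of $I$ of weight at most $1$ lie in $L^+G^{\mathrm{sc}}$.
By the Iwahori factorization, the $I$-orbit of the base point is therefore its $U''$-orbit.

Let $\Delta$ be the extension by zero of the constant sheaf on this orbit.
The group $U''$ is normal in $U'$, and $\mc{L}$ is trivial on it.
So the action map defining $\Av(\Delta)$ is an iterated affine bundle over $\Omega$, and $\mc{L}$ is pulled back from $\Omega$.
Thus $\Av(\Delta)$ is a shift of $\mc{W}_f$, and we conclude by Proposition \ref{prop:compare} (3).
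\end{proof}

\subsection{Degenerate sheaves}
A pure object is called \emph{degenerate} if it is a summand of a finite sum of shifts of objects $IC_w\star R\star\mc{S}_V$.
Here $w\in W_H$ is degenerate, $R$ is a Bott--Samelson sheaf, and $V$ has trivial central character.

\begin{lemm}\label{lemm:degenerate}
If $M$ is degenerate, then $\Av(M)=0$.
\end{lemm}
\begin{proof}
We may assume that $M=IC_w\star R$.
Under $P\times^I\Gr\cong\Fl\times\Gr$, we have
\[
M=\mathrm{pr}_{2!}(\mathrm{pr}_1^*IC_w\otimes\widetilde{R}),
\]
where $\widetilde{R}$ is equivariant for the diagonal action of $P$.
Averaging commutes with equivariant pullback and pushforward, and with tensoring by an equivariant sheaf.
So it suffices to show that the average of $IC_w$ on $\Fl$ over $(U_H,\mc{L})$ vanishes.

Let $\mc{K}$ be the $H$-equivariant sheaf on $\Fl\times\Fl$ that restricts to $IC_w$ on $\{1\}\times\Fl$.
Let $\mc{G}$ be the $!$-pushforward of the constant sheaf under
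\[
U_H\to\mathbb{A}^1\times\Fl,\qquad u\mapsto(\chi(u),uB_H).
\]
On $\mathbb{A}^1\times\Fl$, put $\mc{G}':=\mathrm{pr}_{13!}(\mathrm{pr}_{12}^*\mc{G}\otimes\mathrm{pr}_{23}^*\mc{K})$.
The average in question is $\mathrm{pr}_{2!}(\mc{L}\otimes\mc{G}')$.
By (\ref{eqn:fourier}), it is enough to show that $\mc{G}'$ is pulled back from $\Fl$.
By (D3), we may check this for constructible sheaves over $\mathbb{C}$.

Let $\mu\colon T^*\Fl\to\fk{h}^*$ be the moment map.
A covector $(\eta_1,\eta_2)$ in the singular support of $\mc{K}$ satisfies
\[
\mu(\eta_2)=-\mu(\eta_1)\in\ol{d(\wh{\OO}_w)}.
\]
In particular, $\eta_2=0$ forces $\eta_1=0$, so the tensor product above is noncharacteristic.
Since $\mathrm{pr}_{13}$ is proper, every covector $(\tau,\eta)$ in the singular support of $\mc{G}'$ has $\mu(\eta)\in\ol{d(\wh{\OO}_w)}$; see \cite[\S5.4]{KS}.

On the other hand, $\mc{G}'$ is $U_H$-equivariant, where $U_H$ translates $\mathbb{A}^1$ through $\chi$.
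This gives $\mu(\eta)\in-\tau f+\fk{h}_{\geq0}$.
Applying $z^2\mathrm{Ad}\,\lambda(z)$ and letting $z\to0$, we find $-\tau f\in\ol{d(\wh{\OO}_w)}$.
As $w$ is degenerate, $\tau=0$.
Hence $\mc{G}'$ is pulled back from $\Fl$, by \cite[Proposition 5.4.5]{KS}.
\end{proof}

\subsection{Pure sheaves modulo degenerate sheaves}
By Lemmas \ref{lemm:basic} and \ref{lemm:degenerate}, Theorem \ref{thm:local} follows from the next proposition.

\begin{prop}\label{prop:factor}
Let $M$ be pure.
There is an integer $n$ such that, for every homogeneous $\hG$-stable $J\subset\fk{i}_Z^n$, the morphism $\gamma_{J,M}$ factors through a degenerate object.
\end{prop}
\begin{proof}
In this proof, representations of $\hG$ have trivial central character.
Let $\widetilde{\mc{N}}\to\mc{N}$ be the Springer resolution for $\hG$, and let $\mathbb{X}$ be the coroot lattice of $G$.
For pure $M'$, put
\[
\cl(M'):=\sum_{\nu\in\mathbb{X}}\dim H^*(M'_{t^\nu})\,e^\nu\in\Lambda[\mathbb{X}].
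\]
The classes of the Bott--Samelson sheaves $R$ span $\Lambda[\mathbb{X}]$.
The affine Weyl group $W\ltimes\mathbb{X}$ acts on $\Lambda[\mathbb{X}]$, and we regard $W_H$ as its subgroup attached to $P$.
The usual computation of convolution in the Hecke algebra gives
\begin{equation}\label{eqn:hecke}
\cl(IC_w\star R)=C_w\cdot\cl(R).
\end{equation}

By Proposition \ref{prop:compare} (2) and \cite[\S9]{ABG}, there is an equivalence
\[
K^b(\Pure)\simeq D^b\Coh^{\hG_{\mathrm{ad}}\times\mathbb{G}_m}(\widetilde{\mc{N}}),\qquad M'\mapsto\mc{E}_{M'};
\]
see \cite[Theorem 1.1]{AR} for this formulation.
It takes shifts of pure objects to shifts of the grading, and Wakimoto sheaves to line bundles.
It also intertwines the two actions of $\Rep(\hG_{\mathrm{ad}})$, compatibly with tensor products, since it is constructed by convolution with the sheaf of the regular representation.

The Wakimoto sheaves have classes $e^\nu$.
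So the class of $\mc{E}_{M'}$ in $K^{\hG_{\mathrm{ad}}}(\widetilde{\mc{N}})=\mathbb{Z}[\mathbb{X}]$ is $\cl(M')$, up to two fixed automorphisms.
These are the element of $W\ltimes\mathbb{X}$ that moves $I$ to the standard Iwahori subgroup, and possibly $\nu\mapsto-\nu$.

\smallskip
\emph{Step 1: a tilting generator.}
For pure $M'$ and $M''$, the equivalence gives
\begin{equation}\label{eqn:deeq}
\Hom_{\widetilde{\mc{N}}}(\mc{E}_{M'},\mc{E}_{M''})=\bigoplus_{V\text{ irreducible}}\Ext^*(M'\star\mc{S}_V,M'')\otimes V
\end{equation}
for the non-equivariant morphisms.
It also shows that $\Ext^i_{\widetilde{\mc{N}}}(\mc{E}_{M'},\mc{E}_{M''})=0$ for $i\neq0$.

Finitely many line bundles generate $D^b\Coh(\widetilde{\mc{N}})$.
After adding a summand to $M$, we may therefore assume that $\mc{E}_M$ is a generator.
The algebra $\mc{A}:=\End_{\widetilde{\mc{N}}}(\mc{E}_M)$ is finite over its center $\mc{O}(\mc{N})$.
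The functor $R\Hom(\mc{E}_M,-)$ identifies quasi-coherent complexes with complexes of right $\mc{A}$-modules.
Each $\mc{E}_{M'}$ corresponds to a module of finite projective dimension without higher $\Ext$ into $\mc{A}$, that is, to a projective module.

By (\ref{eqn:central}) and (\ref{eqn:deeq}), the operators $\gamma_J$ define a graded $\hG$-equivariant homomorphism from $\Sym(\hg)$ to the center $\mc{O}(\mc{N})$.
On each simple factor of $\hg$ it is a scalar multiple of the restriction map, and it kills the center of $\hg$.
So it sends $\fk{i}_Z$ into the ideal of $Z\subset\mc{N}$.

\smallskip
\emph{Step 2: the support of the quotient.}
Let $\fk{d}\subset\mc{A}$ be the ideal of endomorphisms that factor through $\mc{E}_{M'}$ for some degenerate $M'$.
We claim that $\mc{A}/\fk{d}$ is supported on $Z$.

Let $\xi$ be a closed point of its support.
Choose a simple $\mc{A}/\fk{d}$-module $\omega$ on which the center acts through $\xi$, and let $\mc{C}$ be the corresponding complex on $\widetilde{\mc{N}}$.
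The space $R\Hom(\mc{P},\mc{C})$ is finite-dimensional for every perfect $\mc{P}$.
Hence the pushforward of $\mc{C}$ along the affine map to the flag variety $\mc{B}$ is perfect.
So $\mc{C}$ is a bounded coherent complex, supported set-theoretically on $\mc{B}_\xi$.

The Euler characteristic of $R\Hom(\mc{E}_{M'},\mc{C})$ is a linear function $\epsilon$ of $\cl(M')$.
It has three properties.
\begin{enumerate}
\item[(a)] It is nonzero, since $\epsilon(\cl(M))=\dim\omega$.
\item[(b)] It vanishes on $C_w\Lambda[\mathbb{X}]$ for degenerate $w$.
Indeed, for degenerate $M'$, the projective module corresponding to $\mc{E}_{M'}$ has its trace ideal in $\fk{d}$, and so it has no nonzero map to $\omega$.
Now use (\ref{eqn:hecke}).
\item[(c)] It factors through the image $\mc{H}$ of the Chern character $\Lambda[\mathbb{X}]\to H^*(\mc{B}_\xi)$.
This follows from the Riemann--Roch theorem on $\mc{B}_\xi$, as the kernel of the Chern character is stable under the two automorphisms above.
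\end{enumerate}
For the last point, note that $H^*(\mc{B})\to H^*(\mc{B}_\xi)$ is graded and $W$-equivariant.
So $W\ltimes\mathbb{X}$ acts on $\mc{H}$, and $\mathbb{X}$ acts trivially on the graded pieces of the filtration by degree.
As $W_H$ is finite, the representation $\mc{H}$ of $W_H$ is therefore isomorphic to a subrepresentation of the restriction of the Springer representation $H^*(\mc{B}_\xi)$.

By (a) and (b), $\mc{H}$ has an irreducible quotient killed by all degenerate $C_w$.
Lemma \ref{lemm:springer} gives $\xi\in Z$.

\smallskip
\emph{Step 3: equivariance.}
By Steps 1 and 2, some power $\fk{i}_Z^n$ maps into $\fk{d}$.
Let $J\subset\fk{i}_Z^n$ be homogeneous and $\hG$-stable.
For some degenerate $M'$, the image of $J$ in $\mc{A}$ lies in the image of the composition map from
\[
\Hom(\mc{E}_{M'},\mc{E}_M)\otimes\Hom(\mc{E}_M,\mc{E}_{M'}).
\]
Since $\hG\times\mathbb{G}_m$ is reductive, $J$ lifts equivariantly to $V_1\otimes V_2$, where $V_1$ and $V_2$ are finite-dimensional graded subrepresentations of the two factors.
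Then $\mc{E}_M\otimes J\to\mc{E}_M$ factors equivariantly through $\mc{E}_{M'}\otimes V_1$, which corresponds to a degenerate object.
\end{proof}

\section{Generalized Whittaker models on $\Bun_G$}\label{sec:global}
Let $\beta\colon\Gr\to\Bun_G$ be the Beauville--Laszlo map, which modifies the trivial bundle at $x$.

\begin{lemm}\label{lemm:unfold}
Up to a fixed shift, there is an isomorphism
\[
\Wh_f(i_1^*(K\star A))\cong R\Gamma_c(\Gr,(\mc{W}_f\star K)\otimes\beta^*A),
\]
natural in $K\in\Sph$ and $A\in\mc{D}(\Bun_G)$.
\end{lemm}
\begin{proof}
The convolution Grassmannian is the pullback of the global Hecke stack along $\beta$.
By base change and the projection formula, the right-hand side is $R\Gamma_c(\Gr,\mc{W}_f\otimes\beta^*(K\star A))$.
So we may assume that $K=\one$.

Let $\widetilde{\Omega}$ be the group of sections of $U$ over the complement of $x$ in the curve whose expansion at $x$ lies in $U'$.
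The logarithm identifies it with the positive Banach--Colmez space
\[
\bigoplus_{i\geq2}\fk{g}_i\otimes_FH^0(\mc{O}(\lfloor i/2\rfloor x)).
\]
Filtering $U$ by weight and using the fundamental exact sequence, we see that $\widetilde{\Omega}\to\Omega$ is a $U(F)$-torsor.

An element of $\widetilde{\Omega}$ trivializes the corresponding modification.
So $\beta|_\Omega$ is the composition
\[
\Omega\to[*/U(F)]\to[*/G(F)]\xrightarrow{i_1}\Bun_G.
\]
The homomorphism $\chi\colon\widetilde{\Omega}\to H^0(\mc{O}(x))$ shows in the same way that $\mc{L}|_\Omega$ is pulled back from the character $(\psi\circ\chi)^{-1}$ of $U(F)$.
Since $U(F)$ is a union of open pro-$p$ subgroups, we get
\[
R\Gamma_c(\Omega,\mc{L}\otimes\beta^*A)\cong\bigl(R\Gamma_c(\widetilde{\Omega},\Lambda)\otimes(\psi\circ\chi)^{-1}\otimes i_1^*A\bigr)_{U(F)}.
\]
By (D1), $R\Gamma_c(\widetilde{\Omega},\Lambda)$ is a shift of $\Lambda$.
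The action of $U(F)$ on it is trivial, as it extends to the connected group $\widetilde{\Omega}$.
\end{proof}

Combining this lemma with Theorem \ref{thm:local}, we obtain a uniform statement.

\begin{thm}\label{thm:uniform}
There is an integer $n$ such that $\Wh_f(i_1^*\gamma_{J,A})=0$ for all $A\in\mc{D}(\Bun_G)$ and all homogeneous $\hG$-stable $J\subset\fk{i}_Z^n$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The isomorphism $\Bun_G\cong\Bun_{G_b}$ of \cite[\S III.4]{FS} is compatible with Hecke stacks, so we may assume that $b=1$.
Suppose that $\OO\not\subset\ol{d(\wh{\OO})}$.
We must show that $\Wh_f(i_1^*A)=0$.
By (\ref{eqn:galois}), $Z$ does not contain $\wh{\OO}$.

Under (\ref{eqn:derSat}), the exact functor $K\mapsto\Wh_f(i_1^*(K\star A))$ has the form $K\mapsto(K\otimes\mc{M})^{\hG}$, for an equivariant dg-module $\mc{M}$ over $\Sym(\hg[-2])$.
Theorem \ref{thm:uniform}, applied to all $\mc{S}_V\star A$, shows that $\fk{i}_Z^n$ annihilates $H^*(\mc{M})$.

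Let $K$ be the Koszul complex on a finite-dimensional graded $\hG$-stable space of generators of $\fk{i}_Z$.
Its support is $Z$, so $(K\otimes V)\star A=0$ for all $V\in\Rep(\hG)$.
Hence $K\otimes\mc{M}=0$.
After forgetting the $\hG$-action, $K\otimes\mc{M}$ is obtained from $\mc{M}$ by successively taking cones of operators that are nilpotent on cohomology.
Such a cone vanishes only if its source does.
Thus $\mc{M}=0$, and $\Wh_f(i_1^*A)=\mc{M}^{\hG}=0$.
\end{proof}

\section{Derived Satake and a moving leg}\label{sec:moving}
\subsection{The commutator}
Let $i$ be the inclusion of $x$ in $\Div$, and fix an isomorphism $i^!\Lambda\cong\Lambda[-2]$.
For sheaves $A,A'$ on a stack over $\Div$ and a morphism $h\colon i^*A\to i^*A'[n]$, define $\Gys(h)$ as the composition
\[
A\to i_*i^*A\xrightarrow{h}i_*i^*A'[n]=A'\otimes i_*\Lambda[n]\to A'[n+2].
\]
The category $\Sph$ acts on $\mc{D}(\Bun_G\times\Div)$ by modifications at the fixed point $x$.
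Fusion gives an isomorphism $T_V(\mc{S}_J\star A)\cong\mc{S}_J\star T_VA$.
The identity (\ref{eqn:central}) now acquires a correction term.

\begin{prop}\label{prop:commutator}
There is a $\hG$-equivariant linear map $c\colon\hg\to\hg$, invertible on $[\hg,\hg]$, with the following property.
For $J\subset\Sym^m(\hg)$ stable under $\hG$, for $V\in\Rep({}^LG)$ and for $A\in\mc{D}(\Bun_G)$, we have
\[
T_V(\gamma_{J,A})-\gamma_{J,T_VA}=\Gys(\partial_{J,V}\star A).
\]
Here, for a basis $(x_j)$ of $\hg$, the morphism $\partial_{J,V}\colon\mc{S}_{J\otimes V}\to\mc{S}_V[2m-2]$ corresponds under (\ref{eqn:derSat}) to
\[
J\otimes V\to\Sym^{m-1}(\hg)\otimes V,\qquad g\otimes v\mapsto\sum_j\frac{\partial g}{\partial x_j}\otimes c(x_j)v.
\]
\end{prop}
\begin{proof}
We work on the local Hecke stack with one leg at $x$ and one leg $y$ running over $\Div$.
Its fiber at $y=x$ is $\Hck$.
Let $\mc{S}_V^y$ be the Satake sheaf on the moving leg.
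For $K\in\Sph$, the convolutions $\mc{S}_V^y\star K$ and $K\star\mc{S}^y_V$ are identified over $y\neq x$, naturally in $K$.
For $K=\mc{S}_{V'}$, this identification extends uniquely over $x$, and both sides are the fusion product $\mc{S}_{V'\boxtimes V}$ of \cite[\S VI.9]{FS}.

Let $g\colon\mc{S}_{V'}\to\mc{S}_{V''}[2m]$ be a morphism in $\Sph$.
The difference
\[
\mathrm{id}\star g-g\star\mathrm{id}\colon\mc{S}_{V'\boxtimes V}\to\mc{S}_{V''\boxtimes V}[2m]
\]
comes with a nullhomotopy over $y\neq x$.
So it lifts canonically to $i_*i^!\mc{S}_{V''\boxtimes V}[2m]$.
The fusion product is ULA, and hence $i^!=i^*[-2]$ on it.
The difference is therefore $\Gys(\partial_Vg)$ for a canonical morphism
\[
\partial_Vg\colon\mc{S}_{V'\otimes V}\to\mc{S}_{V''\otimes V}[2m-2].
\]
The action of kernels on $A$ is $\mc{D}(\Div)$-linear and commutes with $\Gys$.
It remains to compute $\partial_V\gamma_J$.

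The identification over $y\neq x$ is natural and compatible with convolution on each leg.
Consequently $\partial_V$ satisfies the Leibniz rule for composition, and commutes with convolution by Satake sheaves.
For the same reason it is natural in $V$, and
\[
\partial_{V_1\otimes V_2}=\partial_{V_1}\otimes1+1\otimes\partial_{V_2}.
\]
It vanishes on morphisms of degree $0$, since perverse sheaves have no negative $\Ext$ groups.

In particular, the maps $\partial_V\gamma_{\hg}\in\Hom_{\hG}(\hg\otimes V,V)$ assign to each element of $\hg$ a derivation of the fiber functor of $\Rep({}^LG)$.
By Tannakian duality, they are given by an equivariant linear map $c\colon\hg\to\hg$.
Now $\gamma_J$ is the inclusion $J\subset\hg^{\otimes m}$ followed by $m$ copies of $\gamma_{\hg}$.
The Leibniz rule gives $\partial_V\gamma_J=\partial_{J,V}$.

Finally, we show that $c$ is nonzero on each simple factor $\hg_1$.
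Let $\nu$ be the highest weight of $\hg_1$, and take $V=[\hg,\hg]$.
Let $\kappa\colon\mc{S}_{\hg_1}\to\mc{S}_{\hg_1}[2]$ correspond, in equal characteristic, to the equivariant Chern class of the determinant line bundle of the adjoint representation.
At the $T$-fixed point $t^\nu$, it restricts to the class in $H^2(BT)$ of a character $\kappa_\nu$ with $\langle\kappa_\nu,\nu\rangle\neq0$.
As an element of $\Hom_{\hG}(\hg_1,\hg_1\otimes\hg)$, it involves only $\hg_1$ and the center of $\hg$.
So $c|_{\hg_1}=0$ would imply $\partial_V\kappa=0$.

Work \'etale locally near $x$, and consider the section that modifies the trivial $T$-bundle by $\nu$ at $x$ and by $\nu$ at $y$.
On this section, $\mc{S}_{\hg_1\boxtimes V}$ is a shifted local system of rank one, and both convolution maps are isomorphisms over it.
In one order, the modification at $x$ is applied to the trivial bundle.
In the other, it is applied to $\mc{O}(\pm\nu y)$.
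Hence $\partial_V\kappa$ restricts to $\pm\langle\kappa_\nu,\nu\rangle$ times the Chern class, with support in $x$, of the line bundle $y\mapsto\mc{O}(y)|_x$ with its canonical section.

Pull this class back along the $F^\times$-torsor $H^0(\mc{O}(1))\setminus\{0\}\to\Div$.
The section becomes evaluation at $x$, which is the restriction of the $F$-torsor $H^0(\mc{O}(1))\to\mathbb{A}^1$.
Near each of its zeros, this map is a pro-$p$ cover of a disc around $0$.
Pullback along such a cover is injective on cohomology, so the generator of $H^2_{\{0\}}(\mathbb{A}^1)$ has nonzero pullback.
Thus $\partial_V\kappa\neq0$.
\end{proof}

\subsection{Annihilators of Hecke eigensheaves}
Let $\varphi$ be a semisimple parameter.
By an \emph{eigensheaf for $\varphi$} we mean an object $\mc{F}\in\mc{D}(\Bun_G)$ with isomorphisms $\mc{S}_V\star\mc{F}\cong\mc{F}\otimes V$, natural and monoidal in $V\in\Rep(\hG)$.
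For $V\in\Rep({}^LG)$, we require them to extend to isomorphisms $T_V\mc{F}\cong\mc{F}\boxtimes V_\varphi$.

\begin{prop}\label{prop:eigen}
If a homogeneous $\hG$-stable ideal kills a nonzero eigensheaf for $\varphi$, then it vanishes on $\mc{V}_\varphi$.
\end{prop}
\begin{proof}
Let $\mc{F}$ be the eigensheaf.
By (\ref{eqn:central}), the components of $\gamma_{\hg,\mc{F}}\colon\mc{F}\otimes\hg\to\mc{F}[2]$ define an algebra homomorphism $\Sym(\hg)\to\Ext^*(\mc{F},\mc{F})$, which computes all $\gamma_{J,\mc{F}}$.
Its kernel $\fk{b}$ is a proper ideal.
Let $\fk{a}$ be the largest $\hG$-stable ideal in $\fk{b}$.
We must show that $\fk{a}$ vanishes on $\mc{V}_\varphi$.

Since $\gamma_{\hg}$ extends over $\Div$, the map $\hg_\varphi(-1)\to\Ext^2(\mc{F},\mc{F})$ is $W_F$-invariant.
So the zero set $Y$ of $\fk{b}$ lies in $\mc{V}_\varphi$.
The zero set of $\fk{a}$ is $Y':=\ol{\hG\cdot Y}$, a union of nilpotent orbits.

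Let $J\subset\fk{a}$ be homogeneous and $\hG$-stable, and let $V$ be a faithful representation of ${}^LG$.
Then $T_V(\gamma_{J,\mc{F}})=0$, and $\gamma_{J,T_V\mc{F}}=0$ because $T_V\mc{F}\cong\mc{F}\boxtimes V_\varphi$.
By Proposition \ref{prop:commutator}, $\Gys(\partial_{J,V}\star\mc{F})=0$.
Its source and target are external products, so this identity takes place in
\[
J^*\otimes\Ext^*(\mc{F},\mc{F})\otimes H^*(W_F,\End V_\varphi).
\]
By Poincar\'e duality on $\Div$, the map $\Gys\colon\End V\to H^2(W_F,\End V_\varphi)$ is the transpose of the inclusion of $H^0(W_F,(\End V_\varphi)^*(1))$.
That space surjects onto $\mc{V}_\varphi$, as $\varphi$ is semisimple.
Writing $\partial_v$ for the derivative in the direction $v\in\hg^*$, we conclude that
\begin{equation}\label{eqn:derivative}
\partial_v(\fk{a})\subset\fk{b}\qquad\text{for all }v\in c^*(\mc{V}_\varphi).
\end{equation}

Choose an orbit $\wh{\OO}$ that is open in $Y'$.
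It meets $Y$.
Let $\fk{p}$ and $\fk{j}$ be the ideals of the closure of $\wh{\OO}$ and of $Y'\setminus\wh{\OO}$.
Let $m\geq1$ be the least integer such that $\fk{p}^m\fk{j}^s\subset\fk{b}$ for some $s$.
Then $\fk{p}^m\fk{j}^s\subset\fk{a}$.
By minimality, there is a point $\xi\in Y\cap\wh{\OO}$ such that $\fk{p}^{m-1}$ is not contained in the localization $\fk{b}_\xi$.

Suppose that some $v\in c^*(\mc{V}_\varphi)$ is not tangent to $\wh{\OO}$ at $\xi$.
Take $g\in\fk{p}$ with $\partial_vg(\xi)\neq0$, and $h\in\fk{j}^s$ with $h(\xi)\neq0$.
By (\ref{eqn:derivative}),
\[
m\,g^{m-1}h\,\partial_vg+g^m\partial_vh\in\fk{b}.
\]
Since $g^m\in\fk{b}_\xi$, we get $g^{m-1}\in\fk{b}_\xi$.
These $g$ are Zariski dense in a finite-dimensional space of generators of $\fk{p}$, so their $(m-1)$-st powers generate $\fk{p}^{m-1}$.
This is a contradiction.

Thus $c^*(\mc{V}_\varphi)\subset\hg\cdot\xi$.
The map $c^*$ scales the simple factors by nonzero constants, which preserves $\hg\cdot\xi$.
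So $\mc{V}_\varphi\subset\hg\cdot\xi$.
As $\xi\in\mc{V}_\varphi$, taking $W_F$-isotypic parts gives $\mc{V}_\varphi=H^0(W_F,\hg_\varphi)\cdot\xi$.
Hence the orbit of $\xi$ under the centralizer of $\varphi$ is dense in $\mc{V}_\varphi$, and $\mc{V}_\varphi\subset Y'$.
\end{proof}

\section{Langlands quotients with trivial monodromy}\label{sec:reps}
Let $Q$, $L$, $\sigma$ and $\pi$ be as in Theorem \ref{thm:mainrep}, except that we do not assume dominance until the last step.
Put $\varphi=\varphi_\pi$.
By \cite[Corollary IX.7.3]{FS}, it is the composition of $\varphi_\sigma$ with ${}^LL\subset{}^LG$.
Let $S\subset\hG$ be the centralizer of $\varphi$, with Lie algebra $\fk{s}$.

Let $\mc{Z}_G$ be the stack of parameters with $N=0$.
Forgetting $N$ gives a map $\Par\to\mc{Z}_G$.
Let $\wh{\mc{Z}}_G$ be the base change of $\mc{Z}_G$ to the completed local ring of its coarse moduli space at $\varphi$.
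The stack $\mc{Z}_G$ is smooth, and its normal space at $\varphi$ is $\fk{s}$.
By Luna's slice theorem, $\wh{\mc{Z}}_G$ is the base change of $\fk{s}/S$ to the completion of $\fk{s}/\!/S$ at $0$.
Its vector bundles are determined, up to isomorphism, by their fibers at $0$ as representations of $S$.

Let $\mc{D}_\varphi\subset\mc{D}(\Bun_G)$ consist of the compact ULA objects on which the maximal ideal of $\varphi$ in the excursion algebra acts nilpotently.
Their stalks have cohomology of finite length.
Through the spectral action, perfect complexes on $\wh{\mc{Z}}_G$ act on $\mc{D}_\varphi$.
We write $\rho*A$ for the action of the vector bundle of $\rho\in\Rep(S)$.

For $V\in\Rep({}^LG)$, let $V^k\subset V_\varphi$ be the part on which a geometric Frobenius has eigenvalues of absolute value $q^{k/2}$.
Then $\mc{S}_V\star A=\bigoplus_kV^k*A$ is the decomposition by Frobenius weights, and $N$ lowers $k$ by $2$.

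\subsection{Constant terms}
Let $\wh{A}$ be the identity component of $Z(\wh{L})^{W_F}$, and let $V_\nu\subset V$ be the weight spaces of $\wh{A}$.
Let $\mc{R}\subset X^*(\wh{A})_{\mathbb{R}}$ be the cone spanned by the weights in the unipotent radical of $\wh{Q}$.
The central exponent of $\sigma$ is an element $e(\sigma)\in X_*(\wh{A})_{\mathbb{R}}$.
It is weakly dominant if it is nonnegative on $\mc{R}$.

Let $Q^-$ be the opposite parabolic subgroup and $\Jac$ its normalized Jacquet functor.
Let $\CT\colon\mc{D}(\Bun_G)\to\mc{D}(\Bun_L)$ be given by $*$-pullback to $\Bun_{Q^-}$ and $!$-pushforward; see \cite{HHS}.
We twist it by a power of the modulus character so that $i_1^*\CT=\Jac\circ\,i_1^*$.
Let $\CT^\theta$ be its restriction to the bundles of degree $\theta\in X^*(\wh{A})$.
Degrees are normalized so that $T_{V_\nu}$ raises them by $\nu$.
Below, a \emph{universal sign} is one that depends only on conventions, and not on $G$, $Q$ or $\sigma$.

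\begin{lemm}\label{lemm:CT}
\begin{enumerate}
\item There is a universal sign $\varepsilon_0$ such that $\CT^\theta\circ\,i_{1!}=0$ unless $\theta\in\varepsilon_0\mc{R}$.
Moreover, $\CT^0\circ\,i_{1!}=i_{1!}\circ\Jac$.
\item The object $\CT^\theta(T_VA)$ has a finite Weil-equivariant filtration whose graded pieces are the $T_{V_\nu}\CT^{\theta-\nu}(A)$, up to shifts depending only on $\nu$.
Morphisms between tautological bundles on $\mc{Z}_G$ respect these filtrations, and act on the graded pieces by their restrictions to $\mc{Z}_L$.
\end{enumerate}
\end{lemm}
\begin{proof}
The first assertion of (1) is the semistability of the trivial bundle.
A reduction of the trivial bundle of degree $0$ is constant, because $H^0(\mc{O})=F$.
So these reductions form the stack $[*/Q^-(F)]$, which gives the second assertion.

For (2), we argue as in \cite[\S IX.7]{FS}.
At a geometric point, a $Q^-$-reduction extends uniquely across a modification.
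So the pullback of the Hecke stack to $\Bun_{Q^-}$ is stratified by the degree $\nu$ of the induced modification of $L$-bundles, and the strata are Hecke stacks for $Q^-$.
Each stratum maps to the fiber product of $\Bun_{Q^-}$ with the Hecke stack of $L$, and this map is locally a base change of $\Gr_{Q^-}\to\Gr_L$.
The $!$-pushforward of $\mc{S}_V$ along it is a shift of $\mc{S}_{V_\nu}$, by \cite[\S VI.7]{FS}.
Excision and base change now give the filtration.

The same argument works with several legs, using the total degree, and it is compatible with fusion by \cite[\S VI.9]{FS}.
Morphisms between tautological bundles are generated by creating legs, applying elements of $W_F$ and annihilating legs; see \cite{LZ} and \cite[\S VIII.4]{FS}.
This gives the last assertion.

A priori, the embedding ${}^LL\subset{}^LG$ occurring here is twisted by a positive unramified character with values in $\wh{A}$.
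By what we have just shown, it takes the parameter of a Jacquet constituent of an irreducible representation to the parameter of that representation.
Comparing with \cite[Corollary IX.7.3]{FS} for all unramified twists of $\sigma$, we see that the twist is trivial.
\end{proof}

\subsection{A complex attached to the projective cover}
The Bernstein block of $\pi$ is the category of modules over an algebra that is finite over its noetherian center.
Complete the center at the maximal ideal of $\pi$, and let $z_1,\dots,z_r$ generate this ideal.
Over the completion, $\pi$ has a projective cover $P_\pi$.
The Koszul complex of $z_1,\dots,z_r$ on $P_\pi$ has cohomology of finite length, and its top cohomology surjects onto $\pi$.
Let $A_\pi\in\mc{D}_\varphi$ be its extension by zero along $i_1$.

For $A\in\mc{D}_\varphi$, the group $\Ext^*(A_\pi,A)$ has a natural filtration with $r+1$ steps.
Its graded pieces are natural subquotients of sums of copies of
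\begin{equation}\label{eqn:multiplicity}
\Hom(P_\pi,H^*(i_1^*A)).
\end{equation}
The functor $\Hom(P_\pi,-)$ is exact, and it vanishes on representations of finite length with no constituent $\pi$.

\begin{lemm}\label{lemm:killed}
If $\Wh_f(\pi)\neq0$, then some power of $\fk{i}_Z$ kills $A_\pi$.
\end{lemm}
\begin{proof}
Take $n$ as in Theorem \ref{thm:uniform}.
Let $J\subset\fk{i}_Z^n$ and $A\in\mc{D}_\varphi$.
The image of $H^*(i_1^*\gamma_{J,A})$ is annihilated by the exact functor $\Wh_f$, so it has no constituent $\pi$.
Hence $\gamma_{J,A}$ induces zero on (\ref{eqn:multiplicity}).

It follows that $\gamma_{J,A}$ induces zero on $\Ext^*(A_\pi,-)$ whenever $J\subset\fk{i}_Z^{n(r+1)}$.
Apply this to $A=\mc{S}_{J^*}\star A_\pi$ and to the coevaluation $A_\pi\to\mc{S}_J\star A$.
By (\ref{eqn:central}), the resulting class is adjoint to $\gamma_{J,A_\pi}$.
\end{proof}

\begin{lemm}\label{lemm:weights}
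There is a universal sign $\varepsilon$ such that $\Ext^*(A_\pi,V^k*A_\pi)=0$ unless $k=2\varepsilon\langle\nu,e(\sigma)\rangle$ for some $\nu\in\mc{R}$.
\end{lemm}
\begin{proof}
If this group is nonzero, then $\pi$ occurs in $H^*(i_1^*(V^k*A_\pi))$.
By Bernstein's second adjointness, $\sigma$ occurs in $\Jac(\pi)$.
By Lemma \ref{lemm:CT}, $\sigma$ therefore occurs with Frobenius weight $k$ in the cohomology of $i_1^*T_{V_\nu}\CT^{-\nu}(A_\pi)$, for some $\nu\in-\varepsilon_0\mc{R}$.

By the Cayley--Hamilton identity on $\mc{Z}_L$, the Frobenius eigenvalues on such a constituent are among those on $(V_\nu)_{\varphi_\sigma}$.
A supercuspidal parameter is a twist of one with finite image by an unramified character with values in $\wh{A}$.
By compatibility with central characters \cite[\S IX.6]{FS}, the absolute value of this character is given by $e(\sigma)$.
So all these eigenvalues have weight $2\langle\nu,e(\sigma)\rangle$, up to a universal sign.
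\end{proof}

\subsection{Construction of an eigensheaf}
Let $\mc{O}_0$ be the structure sheaf of the closed point $BS\subset\wh{\mc{Z}}_G$.
It is perfect, with Koszul resolution by the bundles $\bigwedge^a\fk{s}^*$.
Put
\[
\mc{F}_0:=\mc{O}_0*A_\pi\in\mc{D}_\varphi,\qquad
\mc{F}:=\bigoplus_{\rho\in\mathrm{Irr}(S)}\rho^*\otimes(\rho*\mc{F}_0).
\]
Thus $\mc{F}$ is obtained from $A_\pi$ by acting with the pushforward of $\Lambda$ along the point $\varphi$ of $\wh{\mc{Z}}_G$.
This is a variant of the usual construction of eigensheaves by the spectral action; see \cite{FS,Han}.
We use $\mc{Z}_G$ in place of $\Par$ so that the resolution is finite.

\begin{lemm}\label{lemm:nonzero}
The object $\mc{F}_0$ is nonzero.
\end{lemm}
\begin{proof}
Choose a linear form $\eta$ on $X^*(\wh{A})_{\mathbb{R}}$ that is injective on $X^*(\wh{A})$ and negative on $\varepsilon_0\mc{R}\setminus\{0\}$.
Let $\nu_0$ be the weight of $\wh{A}$ in $\bigwedge^*\fk{s}^*$ on which $\eta$ is largest.
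By Lemma \ref{lemm:CT}, only the weight $\nu_0$ contributes to $\CT^{\nu_0}(\bigwedge^a\fk{s}^**A_\pi)$, and it acts on $\CT^0(A_\pi)$.

We pass to the summand with parameter $\varphi_\sigma$.
The corresponding summand $B$ of $\CT^0(A_\pi)$ is compact and ULA.
It is nonzero, since $\sigma$ occurs in $\Jac(\pi)$.

As $\varphi_\sigma$ is supercuspidal, the zero weight space of $\fk{s}$ is $\fk{z}:=\mathrm{Lie}\,\wh{A}$.
The centralizer $S_L\subset\wh{L}$ of $\varphi_\sigma$ acts trivially on $\fk{z}$.
Let $a_0$ be the dimension of the $\eta$-positive part of $\fk{s}^*$, and let $\delta$ be its determinant, a character of $S_L$.
Then
\[
\bigl(\textstyle\bigwedge^a\fk{s}^*\bigr)_{\nu_0}=\delta\otimes\bigwedge^{a-a_0}\fk{z}^*.
\]
So, up to a common shift, our summand of $\CT^{\nu_0}(\mc{F}_0)$ has a finite filtration with graded pieces
\[
(\delta*B)\otimes\textstyle\bigwedge^{a-a_0}\fk{z}^*\,[a],\qquad a\geq a_0.
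\]
The Koszul differential vanishes at the closed point.
By Lemma \ref{lemm:CT} (2), the maps between consecutive pieces are therefore matrices with entries in the maximal ideal of $\varphi_\sigma$.
This ideal acts nilpotently on $\delta*B$.

The object $\delta*B$ is nonzero, because $\delta$ is invertible.
Choose a stratum on which it has a nonzero stalk, and let $\Pi$ be the top cohomology of that stalk.
In the spectral sequence of the filtration, the highest total degree contains only the copy of $\Pi$ with $a=a_0$.
Only the first differential can reach it.
The cokernel is nonzero, since a nilpotent ideal cannot generate $\Pi$.
Hence $\CT^{\nu_0}(\mc{F}_0)\neq0$.
\end{proof}

\begin{prop}\label{prop:criterion}
Assume that $\Ext^*(A_\pi,V^{-2}*A_\pi)=0$ for all $V\in\Rep({}^LG)$.
Then $\WF(\pi)\subset\ol{d(\hG\cdot\xi)}$ for all $\xi\in\mc{V}_\varphi$.
\end{prop}
\begin{proof}
We first show that $\mc{F}$ is an eigensheaf for $\varphi$.
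The projection formula gives natural monoidal isomorphisms $\mc{S}_V\star\mc{F}\cong\mc{F}\otimes V$.
For $V\in\Rep({}^LG)$, they identify the smooth $W_F$-action with the action on $V_\varphi$.
By (D2), it remains to show that $N$ is equivariantly nullhomotopic on each $T_V(\rho*\mc{F}_0)$.

Equivariant maps between objects of different Frobenius weights vanish.
So it suffices to show that
\[
\Ext^*(V^k*\rho*\mc{F}_0,\ V^{k-2}*\rho*\mc{F}_0)=0.
\]
The representation $\rho$ is a summand of some $(V')^{k'}$.
The object $\mc{F}_0$ is a finite extension of shifts of the $\bigwedge^a\fk{s}^**A_\pi$, and $\bigwedge^a\fk{s}^*$ is a summand of $(\bigwedge^a\hg^*)^0$.
By adjunction, the vanishing reduces to our assumption.
Thus $\mc{F}$ is an eigensheaf, and it is nonzero by Lemma \ref{lemm:nonzero}.

Now let $\Wh_f(\pi)\neq0$, with $\OO$ and $Z$ attached to $f$ as before.
By Lemma \ref{lemm:killed} and the finiteness of the Koszul resolution, some power of $\fk{i}_Z$ kills $\mc{F}_0$.
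By (\ref{eqn:central}), the same power kills every $\rho*\mc{F}_0$, and hence it kills $\mc{F}$.
Proposition \ref{prop:eigen} gives $\mc{V}_\varphi\subset Z=\ol{d(\OO)}$.
By (\ref{eqn:galois}), $\OO\subset\ol{d(\hG\cdot\xi)}$ for all $\xi\in\mc{V}_\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mainrep}]
By Lemma \ref{lemm:weights} and Proposition \ref{prop:criterion}, the conclusion holds whenever $\varepsilon\,e(\sigma)$ is weakly dominant.
It remains to see that the universal sign $\varepsilon$ is $+1$, and one example determines it.

The Steinberg representation of $\mathrm{PGL}_2(F)$ is a quotient of a principal series with antidominant exponent, and its space $\mc{V}_\varphi$ contains a regular nilpotent element.
If $\varepsilon$ were $-1$, its wavefront set would be $\{0\}$.
This is false, since the Steinberg representation is generic.
\end{proof}

\end{document}
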